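# The weights of a real weighted homogeneous singularity are blow-analytic invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach to each real analytic function germ f an element W(f) of a free abelian group, defined from the multiplicities of a resolution. We prove that W is a blow-analytic invariant, and that it records the weights of a semi-weighted homogeneous germ. This proves Fukui's conjecture on weights in every dimension, for blow-analytic equivalence defined by sequences of blow-ups. No convenience, Newton non-degeneracy, semialgebraicity or Jacobian condition is needed.

## 1. Introduction

A *tower* is a finite composition of blow-ups of real analytic manifolds along closed, nowhere dense analytic submanifolds. A homeomorphism germ h of (ℝᵈ,0) is *blow-analytic* if there are towers μ, μ′ over (ℝᵈ,0) such that h∘μ and h⁻¹∘μ′ are analytic. Analytic germs f, g are *blow-analytically equivalent* if f = g∘h for such an h. This is the definition used in [Ab].

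*Arc-analytic* (or blow-Nash) equivalence is more restrictive. It requires h to be semialgebraic and arc-analytic, with Jacobian determinant bounded away from 0. Then h⁻¹ is also arc-analytic [C1, §2.1], so h is blow-analytic by [BM, Theorem 1.1].

Fukui [Fu, Conjecture 9.2] conjectured that blow-analytically equivalent weighted homogeneous polynomials with isolated singularities have the same weights. The best previous results I know are the following.

- Abderrahmane [Ab] proved this in two variables. Koike and Parusiński [KP2] later classified all two-variable germs.
- Fichou and Fukui [FF] treated convenient, Newton non-degenerate polynomials in three variables, under blow-Nash equivalence.
- Campesato [C1] extended that result to all dimensions, with the same restrictions. He also classified Brieskorn polynomials under arc-analytic equivalence [C2].

Call an analytic germ f *semi-weighted homogeneous with weights* q = (q₁,…,q_d), where the qᵢ are positive rationals, if f = f₀ + f₁ and:

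- every monomial x^α of f₀ has q·α = 1;
- every monomial x^α of f₁ has q·α > 1;
- ∇f₀ has no zero in ℝᵈ∖{0}.

The complex singularity need not be isolated. Write |f| ≍ |g| if C⁻¹|f| ≤ |g| ≤ C|f| for some constant C > 0.

**Main Theorem.** *Let f, g be semi-weighted homogeneous germs on (ℝᵈ,0), with weights q, q′. Suppose that |g∘h| ≍ |f| for a blow-analytic homeomorphism h. Then either both germs are nonsingular, or both are singular and*

$$\#\{i:q_i=a\}-\#\{i:q_i=1-a\}=\#\{i:q'_i=a\}-\#\{i:q'_i=1-a\}\qquad(0<a<\tfrac12).$$

*In particular, if all weights are at most ½, then q = q′ up to a permutation.*

The usual normalization qᵢ ≤ ½ is needed for the last assertion, since x₁x₂ has weights (a,1−a) for every rational a in (0,1). It is automatic for singular convenient polynomials. So the theorem contains the invariance of weights proved in [C1].

The theorem also shows that the exponents of a singular Brieskorn polynomial are blow-analytic invariants. This separates the germs x^p + y^{kp} + z^{kp} with p even, the case left open in [KP1].

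There are several variants of blow-analytic equivalence. By principalization, our definition covers homeomorphisms induced by an analytic isomorphism between blow-ups of coherent ideals. Kuo's abstract real modifications [KP2, §2] are a priori more general when d ≥ 3. The theorem applies to those dominated by towers, and I make no claim about others.

### The invariant

Let Λ be the abelian group generated by symbols ⟨a⟩, a ∈ ℚ, with relations

$$\langle a+1\rangle=\langle a\rangle,\qquad \langle -a\rangle=-\langle a\rangle,\qquad \langle 0\rangle=\langle \tfrac12\rangle=0 .$$

It is free on the ⟨a⟩ with 0 < a < ½.

Take a projective log resolution of f over Spec ℝ{x} which is an isomorphism where f ≠ 0. Let ΣNᵢEᵢ be the divisor of f. Let Eᵢ° and Eᵢⱼ° be its open strata of codimension one and two, intersected with the fibre over 0. Put

$$W(f)=\sum_i b(E_i^\circ)\Big\langle \frac1{N_i}\Big\rangle+\sum_{\substack{i<j\\ \gcd(N_i,N_j)=1}} b(E_{ij}^\circ)\left(\Big\langle \frac{N_j^{-1}\bmod N_i}{N_i}\Big\rangle+\Big\langle \frac{N_i^{-1}\bmod N_j}{N_j}\Big\rangle\right).$$

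Here b is the virtual Poincaré polynomial of the real points, evaluated at 1. Sections 3 and 4 show that W(f) is well defined.

**Theorem A.** *Let f, g be any analytic germs. If |g∘h| ≍ |f| for a blow-analytic homeomorphism h, then W(f) = W(g).*

**Theorem B.** *If f is singular and semi-weighted homogeneous with weights q, then W(f) = ⟨q₁⟩ + ⋯ + ⟨q_d⟩.*

*Proof of the Main Theorem.* Analytic arcs lift through towers, so h and h⁻¹ preserve analytic arcs. A germ is nonsingular exactly when it has order 1 along some analytic arc. Hence f is singular if and only if g is. In that case Theorems A and B give Σ⟨qᵢ⟩ = Σ⟨qᵢ′⟩, which is the stated equality. If all weights are at most ½, this determines the weights below ½, and d determines how many equal ½. ∎

The first sum in W is modelled on A'Campo's formula and on the motivic Serre invariant (see [Ni]). Evaluation at 1 was used for blow-Nash equivalence by Fichou [Fi2]. The second sum was suggested by Yasuda's use of double intersections [Ya] and by the symbols of Kontsevich, Pestun and Tschinkel [KPT]. The extension arguments follow Bittner [Bi] and McCrory and Parusiński [MP1].

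Section 7 shows that a new invariant is needed: the virtual Poincaré zeta functions used in [FF, C1] do not determine the weights.

## 2. Conventions and quoted results

A *base* is a scheme quasi-projective over an excellent ℚ-algebra of finite dimension. Schemes over a base S are assumed quasi-projective. Let K₀(S) be their Grothendieck group, with the scissors relations. Let G(S) be its quotient by all classes [V×𝔾ₘ]. Constructible subsets of S-schemes have classes in these groups.

An *snc pair* (Y,D) is a regular scheme with a simple normal crossings divisor. A closed subscheme of Y is *admissible* if it is regular, nowhere dense, and has simple normal crossings with D. A *good compactification* of a regular S-scheme V is an snc pair (Y,D) with Y projective over S and Y∖D = V.

We use the following theorems.

**(R) Resolution** [Te, §1.1]. Every snc pair (Y₀,D₀) over S is a dense open part of a good compactification of Y₀∖D₀. Any two good compactifications of V are dominated by a third. If C ⊂ V is closed, regular and nowhere dense, then its closure is admissible in some good compactification of V.

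**(F1) Weak factorization** [AT, Theorem 1.2.1 and §2.1]. Let Y′ → Y be a projective birational morphism of regular bases, which is an isomorphism over a dense open set V. It factors into blow-ups and blow-downs with regular centres disjoint from V, through regular schemes projective over Y.

**(F2) Weak factorization with boundary** [AKMW, Theorem 0.3.1 and the subsequent remarks; Bi, §2]. In (F1), suppose that Y and Y′ are smooth varieties over a field of characteristic zero, and that both complements of V are snc divisors. Then all intermediate complements can be taken snc, and all centres admissible.

## 3. An additive invariant of functions on schemes

### A symbol for cones

Let σ be a strictly convex rational cone, of full dimension with respect to a lattice. Let m be an integral linear form that is nonnegative on σ. Define c(σ,m) ∈ Λ as follows.

- If dim σ = 1, with primitive generator v, and m(v) > 0, put c(σ,m) = ⟨1/m(v)⟩.
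- If dim σ = 2 and m is primitive, complete m to a basis (ℓ,m) of the dual lattice. Then ℓ maps σ ∩ {m=1} onto an interval with endpoints α < β. Put c(σ,m) = ⟨β⟩ − ⟨α⟩, where ⟨±∞⟩ = 0.
- In all other cases put c(σ,m) = 0.

The second definition does not depend on ℓ, since the other choices are ±ℓ + km with k ∈ ℤ.

For every fan Σ subdividing σ,

$$c(\sigma,m)=\sum_{\tau\in\Sigma,\ \dim\tau=\dim\sigma}c(\tau,m). \tag{1}$$

Indeed, the sum telescopes in dimension two, and the other cases are trivial.

Write c(N₁,…,N_k) for the symbol of the standard orthant with m = (N₁,…,N_k). It vanishes for k = 0 and for k ≥ 3. For k = 1, 2 and positive Nᵢ, it is the coefficient appearing in W. Moreover,

$$c(N_1,\dots,N_k)=0\ \text{ if some }N_i=0,\qquad\qquad c(N,N)=0. \tag{2}$$

To check this for k = 2, note that the only primitive forms concerned are (1,0), (0,1) and (1,1). For these, all finite endpoints are integers.

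### Snc pairs

Let S be a base and f ∈ 𝒪(S). Let (Y,D) be an snc pair over S such that f is invertible on Y∖D. Let Dᵢ be the components of D, and let Nᵢ ≥ 0 be the order of f along Dᵢ. Write D_I° for the set of points lying on Dᵢ exactly for i ∈ I. Put c_I = c((Nᵢ)_{i∈I}) and

$$\Psi_f(Y,D)=\sum_I[D_I^\circ]\otimes c_I\ \in\ G(S)\otimes\Lambda .$$

**Lemma 1.** *Let Y′ → Y be the blow-up of a connected admissible centre C, and let D′ be the reduced preimage of D ∪ C. Then*

$$\Psi_f(Y',D')=\begin{cases}\Psi_f(Y,D)&\text{if }C\subset D,\\ \Psi_f(Y,D)-\Psi_f(C,C\cap D)&\text{otherwise.}\end{cases}$$

*Proof.* Let e = codim C and J = {j : C ⊂ Dⱼ}. The exceptional divisor, which we index by 0, has multiplicity N₀ = Σ_{j∈J} Nⱼ. Nothing changes away from C.

If J is empty, then N₀ = 0, and the exceptional strata contribute nothing by (2). This gives the second case.

Suppose J is nonempty, and fix I ⊃ J. Over C ∩ D_I°, the exceptional divisor is a Zariski locally trivial ℙ^{e−1}-bundle. The strict transforms of the Dⱼ with j ∈ J cut out coordinate hyperplanes in the fibres. Those of the Dᵢ with i ∈ I∖J contain the fibres.

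Decompose ℙ^{e−1} into coordinate tori. In G(S), only the e coordinate points contribute. So the total contribution over C ∩ D_I° is

$$[C\cap D_I^\circ]\otimes\Big((e-|J|)\,c_{I\cup\{0\}}+\sum_{j\in J}c_{(I\setminus\{j\})\cup\{0\}}\Big).$$

If |I| ≥ 2, then c_{I∪{0}} = 0 by dimension. If I = J = {j}, then c_{I∪{0}} = c(Nⱼ,Nⱼ) = 0. The remaining sum equals c_I, by (1) applied to the star subdivision of the orthant at the sum of the basis vectors indexed by J. ∎

The next lemma is proved by reduction to varieties, where (F2) applies.

**Lemma 2.** *Let π: (Y′,D′) → (Y,D) be a projective morphism of snc pairs, with D′ = π⁻¹(D), which is an isomorphism over Y∖D. Then Ψ_f(Y′,D′) = Ψ_f(Y,D).*

*Proof.* We may take S = Y. By spreading out and noetherian induction, an element of G(Y) is zero if its restriction to Spec k(y) is zero for every scheme point y. Since Λ is free, it suffices to compare the fibres over one point y ∈ D.

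By excellence, passing to the completed local ring at y preserves snc pairs and multiplicities. So we may assume

Y = Spec k[[x₁,…,xₙ]] and D = {x₁⋯x_l = 0}.

Discarding a unit, we may take f to be a monomial. Embed Y′ in ℙ^s over Y. The following finitely many data and properties descend to a finitely generated k[x]-subalgebra R of k[[x]]:

- the closed subscheme Y′, and the fact that π is an isomorphism off D;
- a finite family of affine open subsets of ℙ^s covering Y′, on each of which Y′ is defined by s equations;
- on each of these opens, functions zᵢ defining the components of D′, and relations on Y′ expressing each of x₁,…,x_l as a unit times a monomial in the zᵢ.

By Artin approximation [Ar, Theorem 1.10], there are an étale neighbourhood (T,t) of 0 ∈ 𝔸ⁿ_k, with k(t) = k, and a k[x]-homomorphism R → 𝒪(T) congruent to the inclusion modulo (x)². Base change gives a projective morphism T′ → T, which is an isomorphism off {x₁⋯x_l = 0}. Its fibre over t is the closed fibre of π.

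Let p be a closed point of this fibre. The s equations, together with the zᵢ vanishing at p, are linearly independent in the cotangent space of the ambient scheme at p. This holds for Y′, and it depends only on the data modulo (x)², so it holds for T′.

After shrinking T, it follows that T′ is smooth and that the preimage of {x₁⋯x_l = 0} is snc. Its strata and multiplicities along the fibre are those of (Y′,D′). Now apply (F2) and Lemma 1 to T′ → T, and restrict the resulting equality to t. ∎

**Proposition 3.** *There is a unique homomorphism Ψ_f^S: K₀(S) → G(S)⊗Λ which vanishes on schemes over {f=0} and satisfies Ψ_f^S(V) = Ψ_f(Y,D) whenever f is invertible on V and (Y,D) is a good compactification of V. For p: S′ → S it has the following properties.*

1. *If p is projective and V is an S′-scheme, then* $\Psi^S_f(V)=p_*\Psi^{S'}_{f\circ p}(V)$.
2. *If p is a regular morphism of bases and V is an S-scheme, then* $p^*\Psi^S_f(V)=\Psi^{S'}_{f\circ p}(V\times_SS')$.

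*Proof.* For regular V on which f is invertible, the value is well defined by (R) and Lemma 2. By (R) and Lemma 1, it satisfies the scissors relation for regular closed subschemes. These generators and relations present the Grothendieck group of schemes over {f≠0}, because regular stratifications exist and have common refinements.

For (1), a good compactification over S′ is also one over S. For (2), regular base change preserves good compactifications and multiplicities. ∎

## 4. Real points

A *manifold germ* X is the germ of a real analytic manifold along a compact set K which is the zero set of an analytic function κ. We call κ an *equation* of K. Let 𝒪(X) be the ring of germs of analytic functions along K, and put S_X = Spec 𝒪(X).

This ring is noetherian [Fr]. Its maximal ideals are the points of K, and its completions there are the usual power series rings. It is therefore regular. It is excellent by the Jacobian criterion [Ma, Theorem 102], applied after embedding X in a Euclidean space. Thus S_X is a base.

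For a subscheme V of ℙ^s over S_X, the set V(ℝ) of real points lies in K × ℝℙ^s. If V is regular at a real point, its equations define an analytic submanifold germ of X × ℝℙ^s there. A nowhere dense closed subscheme of V cuts out a nowhere dense subset of this submanifold.

In particular, if Y is regular and projective and κ vanishes on Y, then Y(ℝ) is a compact manifold. Let P(Y) be the sum of its Betti numbers modulo 2.

**Proposition 4.** *There is a unique homomorphism b = b_X: G(S_X) → ℤ such that:*

1. *b(Y) = P(Y) if Y is regular and projective and some equation of K vanishes on Y;*
2. *b(V) = 0 if V(ℝ) is empty.*

*Proof.* Fix κ, and consider first schemes over {κ=0}. For the blow-up Y′ of a regular projective Y along a regular centre C, with exceptional divisor E, the blow-up formula for compact manifolds gives

$$P(Y')-P(E)=P(Y)-P(C).\tag{3}$$

As in [MP1], we define b and prove its additivity by induction on the dimension of a projective closure.

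For regular V, choose a regular projective Y containing V as a dense open set. Put b(V) = P(Y) − b(Y∖V). This is independent of Y, by (F1), (3) and the induction hypothesis. Using the same Y for V and V∖C shows that b(V) = b(V∖C) + b(C) for every closed nowhere dense C ⊂ V.

For an arbitrary reduced V, put b(V) = b(V₀) + b(V∖V₀), with V₀ dense, open and regular. The preceding relation shows that this is independent of V₀ and additive.

If a regular V has no real points, then neither does Y, since V(ℝ) is dense in Y(ℝ). Property (2) follows by induction. The identity b(V×ℙ¹) = 2b(V) holds for regular projective V, and these generate the Grothendieck group. Hence b(V×𝔾ₘ) = 0.

For a general S_X-scheme, put b(V) = b(V ∩ {κ=0}). Property (2), together with property (1) for κ, determines b. Given another equation κ′, the homomorphism built from κκ′ satisfies (1) for both κ and κ′. So b does not depend on κ. ∎

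For f ∈ 𝒪(X) and an S_X-scheme or constructible set V, define

$$W_X(V,f)=(b_X\otimes 1)\,\Psi_f^{S_X}(V)\in\Lambda .$$

This is additive in V. For X = (ℝᵈ,0) and V = S_X, it is the invariant W(f) of the introduction.

A constructible set A ⊂ S_X is given by finitely many equations and inequations. The same conditions define a germ along K of a subset of X. We denote this germ by A^an.

**Lemma 5.** *Let A, A′ ⊂ S_X be constructible, with A^an = A′^an. If |f| ≍ |g| on this germ, then W_X(A,f) = W_X(A′,g).*

*Proof.* We first show that W_X(A,f) = 0 when A^an is empty. By additivity we may assume that A is a regular subscheme on which f is invertible. Let (Y,D) be a good compactification. If Y had a real point, the manifold germ defined by Y there would contain points off D arbitrarily close to it. These project into A^an, a contradiction. So Y(ℝ) is empty, and Proposition 4(2) applies.

We may therefore assume A = A′. The part of A where exactly one of f, g vanishes has empty germ. The part where both vanish contributes zero. So we may also assume that A is regular and that both functions are invertible on it.

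At a real point of a good compactification, both f and g are units times monomials in local equations of the components of D. These equations are part of a system of analytic coordinates. Comparability forces the two monomials to have the same exponents. Thus f and g have the same symbol c_I on every stratum with a real point. ∎

## 5. Proof of Theorem A

The centres of a tower need not be algebraic over the original ring, and they need not lie in {f=0}. The next lemma handles both difficulties.

If μ: M → X is a tower, we regard M as a germ along μ⁻¹(K). Products are germs along the product of the compact sets. We use the same letter for a function or constructible set and for its pullback by a projection.

**Lemma 6.** *For each tower μ: M → X there is a constructible set A ⊂ S_M with the following property. For every manifold germ T, every constructible V ⊂ S_{T×X} and every F ∈ 𝒪(T×X),*

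$$W_{T\times X}(V,F)=W_{T\times M}\big((1\times\mu)^{-1}(V)\cap A,\ F\circ(1\times\mu)\big).$$

*Proof.* It suffices to treat one blow-up, with centre C. For a composition, intersect the pullbacks of the sets obtained at each step.

Let B → S_X be the scheme-theoretic blow-up of the ideal of C. By Cartan's Theorem A, this ideal generates the ideal sheaf of C along K. It becomes invertible on S_M, so we obtain a morphism ι: S_M → B.

The usual blow-up charts show that ι is a homeomorphism on real points, and an isomorphism on completed local rings at those points. All closed points of S_M are real, and B is excellent. Hence ι is a regular morphism, by faithfully flat descent from the completions.

For every B-scheme V′ we have b_X(V′) = b_M(V′ ×_B S_M). Indeed, it suffices to check this for regular projective V′ on which κ vanishes, and then the two real manifolds are the same. Both parts of Proposition 3 now give, for f ∈ 𝒪(X),

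$$W_X(V',f)=W_M(V'\times_BS_M,\ f\circ\mu).\tag{4}$$

The morphism B → S_X is an isomorphism off the centre and a Zariski locally trivial projective bundle over it. So there is a finite partition of S_X into locally closed subschemes, over each of which it has a section. Let A₀ ⊂ B be the union of the images of these sections, and put A = ι⁻¹(A₀).

The morphism S_{T×X} → S_X is flat, as one sees on completions. The base change B_T of B is therefore the blow-up of the ideal of T×C. Let V′ ⊂ B_T be the intersection of the preimages of V and A₀. It maps piecewise isomorphically onto V, so [V′] = [V] in K₀(S_{T×X}). Its preimage in S_{T×M} is (1×μ)⁻¹(V) ∩ A. Apply (4) to the blow-up T×M → T×X. ∎

*Proof of Theorem A.* Put X = (ℝᵈ,0). Choose towers μ: M → X and μ′: M′ → X such that φ = h∘μ and φ′ = h⁻¹∘μ′ are analytic. Let A and A′ be given by Lemma 6. Taking T to be a point gives

$$W(f)=W_M(A,f\circ\mu).$$

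The graph of φ defines a closed immersion S_M → S_{M×X}, whose image Δ has equations x = φ(p). The homomorphisms b_M and b_{M×X} agree on S_M-schemes, by their characterization. So Proposition 3(1) gives

$$W(f)=W_{M\times X}(\Delta\cap A,\ f\circ\mu).$$

Apply Lemma 6 to μ′, with T = M. We obtain

$$W(f)=W_{M\times M'}(\Gamma\cap A\cap A',\ f\circ\mu),\qquad \Gamma=\{\varphi(p)=\mu'(p')\}.$$

By symmetry,

$$W(g)=W_{M\times M'}(\Gamma'\cap A\cap A',\ g\circ\mu'),\qquad \Gamma'=\{\mu(p)=\varphi'(p')\}.$$

The schemes Γ and Γ′ may differ, but both define the real germ {(p,p′) : h(μ(p)) = μ′(p′)}. On this germ, |g∘μ′| = |g∘h∘μ| ≍ |f∘μ|. Lemma 5 gives W(f) = W(g). ∎

## 6. Proof of Theorem B

In this section S = Spec ℝ{x₁,…,x_d}, and all toric varieties are split over ℝ. For an S-scheme U, a function f on U and a locally closed Z ⊂ U, put

$$W(U,f;Z)=(b\otimes1)\big(\Psi_f^U(U)|_Z\big).$$

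This is additive in Z, and it vanishes if Z has no real points. By Proposition 3(2), it does not change when U is replaced by an open neighbourhood of Z.

**Lemma 7.** *Let Q be the affine toric variety of a full-dimensional cone σ, with fixed point o, and let χ^m be a regular monomial on Q. Let ρ: U → Q be an ℝ-morphism with ρ(Z) = {o}. Assume that:*

- *f is a unit times χ^m∘ρ near Z;*
- *at each real point of Z, the completed local ring of U is a power series ring over the completed local ring of Q at o.*

*Then*

$$W(U,f;Z)=b(Z)\sum_{\tau}c(\sigma/\tau,m),$$

*where τ runs over the faces of σ on which m vanishes, and σ/τ is the cone of the corresponding orbit closure.*

*Proof.* Shrink U so that the first assumption holds everywhere. Then {f≠0} is the disjoint union of the preimages V_τ of the torus orbits indexed by these faces τ.

Fix τ, and choose a projective regular subdivision Σ of σ/τ. Its toric variety Q_Σ resolves the orbit closure. Put Y = U ×_Q Q_Σ, and let D be the preimage of the toric boundary. Then Y is projective over U, and Y∖D = V_τ.

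At a real point over Z, the completed local ring of Y is a power series ring over that of Q_Σ. So the open set Y₀ on which (Y,D) is an snc pair contains all real points over Z.

Compactify (Y₀, D∩Y₀) over Y using (R), and apply Proposition 3(1) to the remainder V_τ∖Y₀, which lies over Y∖Y₀. This shows that Ψ_f^U(V_τ) differs from Ψ_f(Y₀, D∩Y₀) only by classes of schemes mapping to Y∖Y₀. These have no real points over Z, so they contribute nothing.

The part of Y over Z is a union of products Z×O, where O runs over the torus orbits of Q_Σ above o. At the real points of such a product, the multiplicities of f are those of χ^m along O. If dim O > 0, then b(Z×O) = 0. The fixed points correspond to the maximal cones τ′ of Σ, and each contributes b(Z)c(τ′,m). By (1), their sum is b(Z)c(σ/τ,m). ∎

*Proof of Theorem B.* Write qᵢ = wᵢ/N, where the wᵢ are positive integers with gcd 1. Then N is the integer w·α, for any monomial x^α of f₀.

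Since f is singular, f₀ has no linear term. Every variable occurs in f₀, since otherwise its axis would be critical. Hence **wᵢ < N for all i**.

**Step 1: the weighted blow-up.** Let B → S be the base change of the toric blow-up of 𝔸ᵈ with weights w. It is projective, and an isomorphism off the origin. Its fibre over the origin is the weighted projective space. This is the disjoint union of tori O_I of dimension |I|−1, indexed by the nonempty sets I of nonzero coordinates. Since f(0) = 0, Proposition 3(1) gives

$$W(f)=\sum_I W(B,f;O_I).$$

Put r = r_I = gcd(wᵢ : i ∈ I). We shall prove

$$W(B,f;O_I)=b(O_I)\,\langle r_I/N\rangle.\tag{5}$$

This implies the theorem, because b(O_I) is 1 if |I| = 1 and 0 otherwise.

**Step 2: a chart along O_I.** Choose a basis s, z₁,…,z_{|I|−1} of the group of Laurent monomials in (xᵢ)_{i∈I}, where s has weight r and each z_l has weight 0. Substitute

$$s=t^r,\qquad x_j=t^{w_j}\xi_j\quad(j\notin I).$$

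For i ∈ I we then have xᵢ = t^{wᵢ}z^{aᵢ}, for suitable integer vectors aᵢ.

Grade by ℤ/r, with deg t = −1, deg ξⱼ = wⱼ and deg z_l = 0. A subscript 0 on a graded ring denotes its part of degree zero. The toric chart along O_I is Spec ℝ[z^{±1},t,ξ]₀, and O_I is the image of {t = ξ = 0}. Let U ⊂ B be the base change of this chart to S.

Write f₁ as a finite sum of monomials of weight greater than N, with analytic coefficients. This shows that, in the graded ring ℝ{x} ⊗_{ℝ[x]} ℝ[z^{±1},t,ξ],

$$f=t^NF,\qquad \deg F=N,\qquad F\equiv F_0(z,\xi):=f_0\big((z^{a_i})_{i\in I},\xi\big)\pmod t .$$

For real z, the map (t,z,ξ) ↦ x is a local diffeomorphism at (1,z,0), and it sends this point to a nonzero real point. Since f₀ = t^N F₀ has no critical point there, F₀ and dF₀ cannot both vanish at (z,0).

So, up to a set without real points, O_I is a finite disjoint union of locally closed sets Z of two kinds:

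- (a) F₀(z,0) is nowhere zero on Z;
- (b) F₀(z,0) = 0 on Z, and (∂F₀/∂v)(z,0) is nowhere zero on Z, for one fixed variable v among the z_l and ξⱼ.

To prove (5), it suffices to show that W(U,f;Z) = b(Z)⟨r/N⟩ for each nonempty Z of either kind.

**Step 3: case (a).** Here F has a nonzero term of degree zero, so r divides N, and F is a unit near Z. Apply Lemma 7 to the projection U → Spec ℝ[t,ξ]₀ and the monomial t^N. The relevant orbit closures are obtained by setting some of the ξⱼ equal to zero.

The only one of dimension one is Spec ℝ[t^r], and its symbol is ⟨r/N⟩. On those of dimension two, the character t^N = (t^r)^{N/r} is not primitive, because r < N. Their symbols vanish, as do those in higher dimension. The total is ⟨r/N⟩.

**Step 4: case (b).** Since F₀ is homogeneous, deg v = N in ℤ/r. Let ξ′ be the list of the ξⱼ other than v, and let η be a new variable of degree N. The substitution η = F defines a morphism

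$$\rho:U\to Q=\operatorname{Spec}\mathbb R[t,\eta,\xi']_0,\qquad f=(t^N\eta)\circ\rho,$$

which sends Z to the fixed point.

Let z⁰ be a real point of Z. By the formal inverse function theorem, replacing the coordinate corresponding to v by F is a change of coordinates in ℝ[[z−z⁰,t,ξ]]. It preserves the grading. Taking parts of degree zero shows that the completed local ring of U is a power series ring over that of Q, in the remaining variables z_l − z_l⁰. So Lemma 7 applies.

The relevant orbit closures are obtained by setting some of the ξ′ equal to zero. All have dimension at least three, except Spec ℝ[t,η]₀. The character lattice of this surface has the basis ℓ, m given by

$$\chi^{\ell}=t^r,\qquad \chi^m=t^N\eta .$$

Its cone is defined by ℓ ≥ 0 and m − (N/r)ℓ ≥ 0. The slice m = 1 is the interval 0 ≤ ℓ ≤ r/N. So the symbol is ⟨r/N⟩ − ⟨0⟩ = ⟨r/N⟩.

This proves (5), and with it Theorem B. ∎

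## 7. The zeta functions do not determine the weights

Let β be the virtual Poincaré polynomial, with β(ℝ) = u. It is additive, multiplicative, and invariant under bijections with Zariski constructible graph [MP1, MP2]. The proofs in [FF, C1] recover the weights from Fichou's zeta functions [Fi1]. These record β of the sets of n-jets along which the function has order n, or has leading term ±tⁿ.

**Proposition 8.** *The polynomials*

$$f=x^3+xy^3+z^3,\qquad g=x^9+xy^2+z^3$$

*have the same naive and signed virtual Poincaré zeta functions. They are not blow-analytically equivalent.*

*Proof.* Both have isolated singularities. Their weights are (1/3, 2/9, 1/3) and (1/9, 4/9, 1/3), so the Main Theorem gives the second assertion.

Let F be either polynomial, with weights q. Consider triples γ of polynomials in t of degree at most n, with γ(0) = 0. For ε ∈ {0,1,−1}, put

$$X_n^\varepsilon=\{\gamma:F(\gamma)\equiv\varepsilon t^n \bmod t^{n+1}\},\qquad X_n=\{\gamma:F(\gamma)\equiv0\bmod t^n\}.$$

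Then Xₙ = X⁰ₙ₋₁ × ℝ³, and the polynomials β(Xₙ^ε) determine the zeta functions. Let I = {i : nqᵢ ∈ ℤ}, and let F_I be the restriction of F to ℝ^I. We claim that

$$u\,\beta(X_n^\varepsilon)-\beta(X_n)=u^{3n-\sum_i\lfloor nq_i\rfloor}\big(u\,\beta(\{F_I=\varepsilon\})-u^{|I|}\big).\tag{6}$$

Partition the jets by the value of e = minᵢ (ord γᵢ)/qᵢ.

Suppose e < n. Let aᵢ be the coefficient of t^{eqᵢ} in γᵢ, taken to be zero if eqᵢ is not an integer. Then a ≠ 0, and we partition further by the first j with ∂ⱼF(a) ≠ 0. The order of ∂ⱼF(γ) is e(1−qⱼ). Hence k = n − e(1−qⱼ) is an integer, and eqⱼ < k ≤ n.

Adding λt^k to γⱼ preserves e, a and j. It changes F(γ) by λ∂ⱼF(a)tⁿ modulo t^{n+1}. So on this piece Xₙ is isomorphic to Xₙ^ε × ℝ, and the piece contributes zero to the left side of (6).

Suppose e ≥ n. Then F(γ) ≡ F_I(a)tⁿ modulo t^{n+1}, where a now lists the coefficients of t^{nqᵢ} for i ∈ I. The 3n − Σ⌊nqᵢ⌋ higher coefficients are free. This proves (6).

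If 3 divides n, then z is a variable of F_I. Forgetting z is a bijection from {F_I = ε} onto ℝ^{|I|−1}. So the right side of (6) is zero for both polynomials.

If 3 does not divide n, then I is empty for both polynomials, and

$$\lfloor n/3\rfloor+\lfloor 2n/9\rfloor=\lfloor n/9\rfloor+\lfloor 4n/9\rfloor .$$

Indeed, both sides equal 0, 0, 1, 2, 3, 3 at n = 1, 2, 4, 5, 7, 8, and both increase by 5 when n increases by 9.

Thus the right side of (6) is the same for f and g for every n. By induction on n, so are all the β(Xₙ^ε). ∎
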